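\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{esint}
\usepackage[colorlinks=true, urlcolor=blue, linkcolor=blue, citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}

\title[Universal Harnack and Liouville type theorems]{Universal Harnack and Liouville type theorems for semilinear heat equations with nonlinearities of variable orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Harnack inequality for positive solutions of $u_t-\Delta u=f(u)$, assuming only that $f\geq 0$ and that $s^{-p}f(s)$ is non-increasing for some $p$ below the Sobolev exponent. The constant depends on $n$ and $p$ alone. The order of growth of $f$ may oscillate in an arbitrary way below $p$, and neither regular variation nor superlinearity is required. We deduce the universal estimate $\int_u^\infty ds/f(s)\geq c\,d^2$, where $d$ is the parabolic distance to the boundary. We also show that, for $f>0$, positive entire solutions are never bounded, and that they exist if and only if the ordinary differential equation $\zeta'=f(\zeta)$ has one. This extends Quittner's Liouville theorem from pure powers to the whole class.
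\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the interior behavior of positive solutions of the semilinear heat equation
\begin{equation}\label{eq:main}
u_t-\Delta u=f(u)
\end{equation}
when the nonlinearity has no scale invariance, not even an asymptotic one. We first obtain a Harnack inequality whose constant is independent of the solution and of the nonlinearity. We then derive from it a universal pointwise estimate and a necessary and sufficient condition for the Liouville property. All the results hold in the full Sobolev subcritical range
\begin{equation}\label{a:p}
1<p<p_S,\qquad p_S=\frac{n+2}{n-2}\ \text{ if } n\geq3,\qquad p_S=\infty\ \text{ if } n\leq 2,
\end{equation}
where $p$ is an upper bound for the order of growth of $f$.

We begin with the elliptic theory, which explains our hypothesis. Gidas and Spruck \cite{GS81a} proved that $-\Delta u=u^p$ has no positive solution in $\R^n$ under \eqref{a:p}, and in \cite{GS81b} they converted Liouville theorems into a priori bounds by blow-up. Homogeneity plays no essential role in the elliptic Liouville theorem. It extends to $-\Delta u=f(u)$ when $s^{-p}f(s)$ is non-increasing, see \cite{GS81a,Bia97} and, for the most general form, Li and Zhang \cite{LZ03}. Universal bounds and Harnack inequalities for subcritical elliptic equations were obtained by Serrin and Zou \cite{SZ02} and by Pol\'a\v{c}ik, Quittner, and Souplet \cite{PQS07a}.

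The parabolic theory is much more recent. For $f(s)=s^p$, the non-existence of positive solutions in $\R^n\times\R$ was proved by Bidaut-V\'eron \cite{BV98} for $p<n(n+2)/(n-1)^2$, by Pol\'a\v{c}ik and Quittner \cite{PQ06} for radial solutions, and by Quittner \cite{Qui16} for $p<n/(n-2)_+$. The whole range \eqref{a:p} was finally reached by Quittner \cite{Qui21}. By \cite{PQS07b}, this theorem implies universal estimates for initial and final singularities, and in particular the type I blow-up rate known from \cite{GK87,GMS04}. The proof in \cite{Qui21} rests on the energy of Giga and Kohn \cite{GK87} in similarity variables, and hence on the homogeneity of $f$.

Several works go beyond pure powers. Hamza and Zaag \cite{HZ22} determined the blow-up rate for logarithmic perturbations of a power. Souplet \cite{Sou23} extended the method of \cite{BV98} to some non-homogeneous nonlinearities, and derived universal estimates when $f$ is regularly varying. Quittner and Souplet \cite{QS24} proved parabolic Liouville theorems up to the Sobolev exponent under regular variation. This assumption means that rescalings of $f$ converge to a power, so that a perturbed Giga--Kohn energy is still available. Differential Harnack inequalities are known in smaller ranges of exponents, see \cite{Lu23}.

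As far as we know, it has remained open whether the parabolic theory holds under the hypothesis of the elliptic one, namely the monotonicity of $s^{-p}f(s)$ for some $p<p_S$. The purpose of this paper is to show that it does. Our proof uses neither similarity variables nor the result of \cite{Qui21}, of which it gives a new proof.

\subsection{Nonlinearities of variable orders}

Throughout the paper $n\geq1$ and $p$ satisfies \eqref{a:p}, unless stated otherwise.

\begin{definition}
We denote by $\F_p$ the class of right-continuous functions $f:(0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{a:f}
s\mapsto s^{-p}f(s)\quad\text{is non-increasing}.
\end{equation}
\end{definition}

For a positive $C^1$ function, \eqref{a:f} says that the local order $sf'(s)/f(s)$ is at most $p$. No lower bound on the order is imposed.

\begin{example}
The following functions belong to $\F_p$.
\begin{enumerate}[(i)]
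\item $f(s)=s^{q}+s^{p}$ for any real $q\leq p$.
\item $f(s)=s^q e^{b\sin(\log s)}$ for $q+|b|\leq p$. If $b\neq0$, it is not regularly varying at $0$ or at $\infty$.
\item $f(s)=\exp\int_1^s q(\sigma)\,d\sigma/\sigma$, where $q\leq p$ is any locally bounded measurable function. Such an $f$ may be close to different powers on arbitrarily long ranges of $s$.
\item $f(s)=s\log^\gamma(K+s)$ for $\gamma>0$ and $K$ large, and $f(s)=s(1-s)_+$.
\end{enumerate}
\end{example}

Downward jumps are allowed in $\F_p$ because they appear in limits of rescaled nonlinearities. Accordingly, we write $Hu=u_t-\Delta u$, and by a \emph{solution} of \eqref{eq:main} in an open set $D\subset\R^{n+1}$ we mean a positive continuous function $u\in W^{2,1}_{2,\mathrm{loc}}(D)$ such that
\begin{equation}\label{eq:solution}
f(u)\leq Hu\leq f(u-)\quad\text{a.e. in } D,
\end{equation}
where $f(s-)$ is the left limit. If $f$ is continuous, then \eqref{eq:solution} is just \eqref{eq:main}, and positive classical solutions are included. Since $Hu$ is locally bounded, solutions belong to $W^{2,1}_{q,\mathrm{loc}}$ for all $q<\infty$.

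\subsection{Main results}

For $z=(x,t)$ we use the centered cylinders $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$, and we omit the center if it is the origin. A constant is called \emph{universal} if it depends only on $n$ and $p$. Our first result says that solutions of \eqref{eq:main} satisfy the same Harnack inequality as caloric functions.

\begin{theorem}\label{thm:Harnack}
There is a universal constant $C$ such that, for every $f\in\F_p$, every $r>0$, and every solution $u$ of \eqref{eq:main} in $Q_{2r}$,
\begin{equation*}
\sup_{B_r\times(-3r^2,-r^2)}u\leq C\inf_{B_r\times(r^2,3r^2)}u.
\end{equation*}
\end{theorem}

For $f(s)=s^p$, Theorem \ref{thm:Harnack} can be deduced from \cite{Qui21,PQS07b} and the linear theory, since the potential $f(u)/u$ is then universally bounded in the interior. No such bound holds in $\F_p$, which contains $f(s)=Ms$ for every $M>0$.

The next result bounds solutions in terms of the life span of the ordinary differential equation,
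\begin{equation*}
\Theta(s)=\int_s^\infty\frac{d\sigma}{f(\sigma)}\in(0,\infty].
\end{equation*}
For an open set $D\subset\R^{n+1}$ and $z\in D$, let $d_D(z)=\sup\{r: Q_r(z)\subset D\}$.

\begin{theorem}\label{thm:universal}
There is a universal constant $c>0$ such that, for every $f\in\F_p$ and every solution $u$ of \eqref{eq:main} in an open set $D$,
\begin{equation*}
\Theta(u(z))\geq c\,d_D(z)^2\quad\text{for all } z\in D.
\end{equation*}
In particular, let $f$ be continuous with $\Theta<\infty$, and let $u$ be a solution in $\R^n\times(0,T)$, $T<\infty$, which is unbounded as $t\to T$. Then
\begin{equation}\label{eq:typeI}
c\min\{t,T-t\}\leq\Theta\big(\|u(\cdot,t)\|_{L^\infty(\R^n)}\big)\leq T-t\quad\text{for all } t\in(0,T).
\end{equation}
\end{theorem}

Thus blow-up in $\R^n$ is of type I, with a universal constant, for every nonlinearity in the class for which the ordinary differential equation blows up. The last result determines exactly when the Liouville property holds.

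\begin{theorem}\label{thm:entire}
Let $f\in\F_p$ be continuous and positive.
\begin{enumerate}[(i)]
\item Equation \eqref{eq:main} has no bounded positive solution in $\R^n\times\R$.
\item Equation \eqref{eq:main} has a positive solution in $\R^n\times\R$ if and only if
\begin{equation*}
\int_0^1\frac{d\sigma}{f(\sigma)}=\int_1^\infty\frac{d\sigma}{f(\sigma)}=\infty.
\end{equation*}
\end{enumerate}
\end{theorem}

We will see in Section \ref{section:counterexample} that all three theorems fail for $p=p_S$. For $p>n/(n-2)$ they also fail if \eqref{a:f} is required only up to a multiplicative constant.

The proofs combine a blow-up argument with a Liouville type theorem. A rescaled solution solves an equation with a different nonlinearity, and the limit nonlinearity need not be a power. We therefore work with a class that is closed under rescalings and limits, and prove the Liouville type theorem for the entire class. The same device is used in \cite{KL21} for nonlocal operators of variable orders. There are two difficulties. First, some members of $\F_p$ do have bounded entire solutions, for instance traveling fronts. What we prove is that every such solution has a \emph{plateau}, that is, a region wide enough to spread in the sense of Aronson and Weinberger \cite{AW78}. This conclusion is stable under limits and suffices for the blow-up argument. Second, there is no Giga--Kohn energy. We replace it by a coercivity estimate: for a solution without plateaus, $u_t$ controls the reaction term in a weighted $L^2$ norm.

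That small dissipation produces a stationary blow-up limit, in contradiction with the elliptic theorem, is the mechanism of \cite{Qui16,Qui21}. Concluding from an $L^2$ bound on the reaction term goes back to \cite{BV98}, where the bound comes from a Bochner type identity. A passage from elliptic to parabolic Liouville theorems by means of an energy identity has recently been carried out for the Lane--Emden system with pure powers in \cite{PLE26}.

Section \ref{section:preliminaries} contains the compactness of the class and the basic properties of plateaus. The Liouville type theorem is proved in Section \ref{section:Liouville}, and Theorem \ref{thm:Harnack} in Section \ref{section:Harnack}. Theorems \ref{thm:universal} and \ref{thm:entire} are deduced in Section \ref{section:universal}, and the counterexamples are given in Section \ref{section:counterexample}. The appendix proves the elliptic Liouville theorem in the form we need.

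\section{Preliminaries}\label{section:preliminaries}

We use freely the maximum principle and the interior $W^{2,1}_q$ estimates for the heat equation \cite{Lie96}. Unless otherwise indicated, $c$ and $C$ denote positive universal constants.

Solutions are supercaloric. Hence, if $B$ is a ball and $\overline B\times[\tau,t]$ lies in the domain of a solution $u$, then
\begin{equation}\label{eq:kernel}
u(x,t)\geq\int_B k_B(x,y,t-\tau)\,u(y,\tau)\,dy\quad\text{for } x\in B.
\end{equation}
Here $k_B$ is the Dirichlet heat kernel of $B$, which is positive and continuous in $B\times B\times(0,\infty)$. We also need an estimate in the opposite direction.

\begin{lemma}\label{lem:past}
Let $w$ be continuous in $\overline{B_L}\times[-T,0]$, with $0\leq w\leq4$. If $Hw\leq C_0$ in the sense of distributions, where $C_0\geq0$, then
\begin{equation*}
w(0,0)\leq(4\pi T)^{-n/2}\int_{B_L}w(y,-T)\,dy+C_0T+\frac{8nT}{L^2}.
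\end{equation*}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the heat kernel of $\R^n$. The function
\begin{equation*}
\Phi(x,t)=\int_{B_L}\Gamma(x-y,t+T)\,w(y,-T)\,dy+C_0(t+T)+\frac{4}{L^2}\big(|x|^2+2n(t+T)\big)
\end{equation*}
satisfies $H\Phi=C_0$ and dominates $w$ on the parabolic boundary. Thus $w(0,0)\leq\Phi(0,0)$.
\end{proof}

\subsection{Scaling and compactness}

For $f\in\F_p$ we write $g(s)=f(s)/s$, and similarly $g_k$, $\bar g$ for $f_k$, $\bar f$. The assumption \eqref{a:f} gives
\begin{equation}\label{eq:monotone}
f(s)\leq f(s-)\leq\Big(\frac s\sigma\Big)^pf(\sigma)\quad\text{for } 0<\sigma<s.
\end{equation}
If $u$ is a solution for $f$ and $M,\ell>0$, then
\begin{equation}\label{eq:rescale}
\bar u(x,t)=\frac1M\,u(x_0+\ell x,t_0+\ell^2t)
\end{equation}
is a solution for the nonlinearity $\bar f\in\F_p$ determined by $\bar g(s)=\ell^2g(Ms)$. The next lemma allows us to pass to the limit in such rescalings.

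\begin{lemma}\label{lem:compactness}
Let $R_k\to\infty$, $\theta_k\to0^+$, and $\Lambda>0$. Let $u_k$ be a solution in $Q_{R_k}$ for $f_k\in\F_p$, and suppose that
\begin{equation*}
u_k\leq4,\qquad u_k(0,0)\geq1,\qquad g_k\leq\Lambda\ \text{ on }[\theta_k,4].
\end{equation*}
Then there are $f\in\F_p$, with $g\leq\Lambda$ on $(0,4)$, and a positive solution $u\leq 4$ for $f$ in $\R^{n+1}$, such that along a subsequence $u_k\to u$ locally uniformly and weakly in $W^{2,1}_{2,\mathrm{loc}}$. Moreover,
\begin{equation}\label{eq:semicontinuity}
f(s)\leq\liminf_{k\to\infty}f_k(s_k)\quad\text{and}\quad\limsup_{k\to\infty}f_k(s_k-)\leq f(s-)\quad\text{whenever } s_k\to s>0.
\end{equation}
\end{lemma}

\begin{proof}
We first bound $u_k$ from below. On $\{u_k>\theta_k\}$ we have $Hu_k\leq\Lambda u_k$. Therefore, for any $T>0$, the function $e^{-\Lambda(t+T)}\max\{u_k,\theta_k\}$ is subcaloric. Lemma \ref{lem:past} with $L^2=16nTe^{\Lambda T}$ yields, for $k$ large,
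\begin{equation*}
\int_{B_L}\big(u_k(y,-T)+\theta_k\big)\,dy\geq\frac12(4\pi T)^{n/2}e^{-\Lambda T}.
\end{equation*}
Since $T$ is arbitrary, \eqref{eq:kernel} shows that for every compact set $K$ there is $c_K>0$ with $u_k\geq c_K$ on $K$ for $k$ large. Consequently $0\leq Hu_k\leq4\Lambda$ on $K$ for $k$ large. By the interior estimates, a subsequence converges in the stated sense to a positive function $u$.

The functions $s^{-p}f_k(s)$ are non-increasing, and they are bounded by $\Lambda\min\{s,4\}^{1-p}$ for $s\geq\theta_k$. By Helly's theorem, a subsequence of $f_k$ converges to some $f\in\F_p$ at all continuity points of $f$. Comparing $s_k$ with continuity points on either side of $s$ by means of \eqref{eq:monotone}, we obtain \eqref{eq:semicontinuity}. Finally, we integrate $f_k(u_k)\leq Hu_k\leq f_k(u_k-)$ against a non-negative test function. Then \eqref{eq:semicontinuity} and Fatou's lemma give \eqref{eq:solution} for $u$ and $f$.
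\end{proof}

\subsection{Plateaus}

A solution that exceeds a level $s$ on a ball much larger than $g(4s)^{-1/2}$ grows and spreads. The following lemma makes this uniform in $\F_p$.

\begin{lemma}\label{lem:growth}
There is a universal constant $\rho>0$ with the following property. Let $u$ be a solution for $f\in\F_p$ in a neighborhood of $\overline{B_{2r}(x_0)}\times[t_0,t_0+3r^2]$. Suppose that
\begin{equation*}
u(\cdot,t_0)\geq s\ \text{ in } B_r(x_0)\qquad\text{and}\qquad r^2g(4s)\geq\rho.
\end{equation*}
Then
\begin{enumerate}[(i)]
\item $u(\cdot,t_0+3r^2)\geq2s$ in $B_r(x_0)$,
\item $u(\cdot,t_0+3r^2)\geq s$ in $B_{\sqrt2r}(x_0)$,
\item $u\geq s/2$ in $B_{r/2}(x_0)\times[t_0,t_0+3r^2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:rescale}, we may assume that $(x_0,t_0)=(0,0)$ and $r=s=1$. On $\overline{B_2}\times[0,3]$ let
\begin{equation*}
w=(1+t)\,\eta_+^2,\qquad\eta=1-\frac{|x|^2}{1+t}.
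\end{equation*}
Then $w\in C^{1,1}$, $w\leq4$, and $w\leq u$ on the parabolic boundary. In $\{\eta>0\}$ we compute
\begin{equation*}
Hw=(4n+10)\eta-\eta^2-8.
\end{equation*}
This is non-positive if $\eta\leq\eta_0:=4/(2n+5)$. If $\eta>\eta_0$, then $Hw\leq4n+2$ and $w\geq\eta_0^2$. We choose $\rho=(n+1)(4/\eta_0^2)^p$. Since $f(4)\geq4\rho$, we obtain $Hw\leq f(4)(w/4)^p$ almost everywhere.

On $\{u<w\}$ we have $u<4$, and so $Hu\geq f(4)(u/4)^p$ by \eqref{eq:monotone}. Hence $H(w-u)\leq p\,g(4)(w-u)$ on this set. Multiplying by $(w-u)_+$ and using Gronwall's lemma, we get $u\geq w$. The three assertions follow from the formula for $w$.
\end{proof}

\begin{definition}
A solution $u$ has a \emph{plateau} of height $s>0$, radius $r$, and center $(x_0,t_0)$ if
\begin{equation*}
u(\cdot,t_0)>s\ \text{ on }\overline{B_r(x_0)}\qquad\text{and}\qquad r^2g(4s)>\rho.
\end{equation*}
\end{definition}

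Plateaus of $\bar u$ in \eqref{eq:rescale} correspond to plateaus of $u$, with the height multiplied by $M$ and the radius by $\ell$. Moreover, if the limit $u$ in Lemma \ref{lem:compactness} has a plateau, then by \eqref{eq:semicontinuity} the functions $u_k$ have the same plateau for $k$ large. The next lemma shows that a plateau is detected by the $L^1$ norm, no matter how small its radius is.

\begin{lemma}\label{lem:spreading}
Let $u$ be a solution in $Q_1$ for $f\in\F_p$. If $u$ has a plateau of height $s$, radius $r\leq1/8$, and center in $Q_{1/2}$, then $s\leq C_*\int_{Q_1}u$ for a universal constant $C_*$.
\end{lemma}

\begin{proof}
Let $(x_0,t_0)$ be the center, and set $r_j=2^{j/2}r$ and $t_j=t_0+3r^2(2^j-1)$. Take $N\geq0$ with $1/16<r_N\leq1/8$. For $j\leq N$, the cylinder $\overline{B_{2r_j}(x_0)}\times[t_j,t_{j+1}]$ lies in $Q_1$, and $r_j^2g(4s)\geq\rho$. By Lemma \ref{lem:growth} (ii) and induction, $u(\cdot,t_N)\geq s$ in $B_{r_N}(x_0)$. By Lemma \ref{lem:growth} (iii), $u\geq s/2$ on a cylinder in $Q_1$ whose volume is bounded below by a dimensional constant.
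\end{proof}

\section{Liouville theorem}\label{section:Liouville}

This section proves the Liouville type theorem that will be applied to blow-up limits.

\begin{theorem}\label{thm:Liouville}
Let $f\in\F_p$. Suppose that $f\not\equiv0$ and that $g$ is bounded near $0$. Then every bounded solution of \eqref{eq:main} in $\R^{n+1}$ has a plateau.
\end{theorem}

Since $g$ need not be monotone, we measure the strength of the reaction by
\begin{equation*}
G(s)=\sup_{0<\sigma\leq s}g(\sigma).
\end{equation*}
For $f$ as in Theorem \ref{thm:Liouville}, $G$ is finite and positive, and by \eqref{eq:monotone} it satisfies
\begin{equation}\label{eq:G}
G(s)\leq G(\lambda s)\leq\lambda^{p-1}G(s)\quad\text{for }\lambda\geq1,\qquad f(s-)\leq sG(s).
\end{equation}
The first step is to show that a solution without plateaus dissipates a definite amount of energy near each approximate local maximum.

\begin{lemma}\label{lem:dissipation}
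There is a universal constant $A\geq1$ with the following property. Let $f$ be as in Theorem \ref{thm:Liouville}, and let $u$ be a solution in $\R^{n+1}$ without plateaus. Let $s>0$ and $\ell=G(s)^{-1/2}$. If $u(z)\geq s$ and $u\leq4s$ in $Q_{A\ell}(z)$, then
\begin{equation*}
\int_{Q_{A\ell}(z)\cap\{u>s/A\}}u_t^2\geq\frac1A\,s^2\ell^{n-2}.
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{eq:rescale}, we may assume that $z=0$ and $s=\ell=1$. Suppose that for each $A=k$ the assertion fails for some $u_k$ and $f_k$. Since $G_k(1)=1$, we have $g_k\leq4^{p-1}$ on $(0,4]$, and Lemma \ref{lem:compactness} provides a bounded positive limit $u$. On each compact set $u_k>1/k$ for $k$ large, so $\partial_tu_k\to0$ in $L^2_{\mathrm{loc}}$. Thus $u$ does not depend on $t$. By Theorem \ref{thm:elliptic}, $u$ is a constant, and this constant is at least $1$.

Choose $\sigma_k\leq1$ with $g_k(\sigma_k)>1/2$, and let $r^2=2\rho$. For $k$ large, $u_k(\cdot,0)>1/2>\sigma_k/4$ on $\overline{B_r}$. Hence $u_k$ has a plateau of height $\sigma_k/4$, which is a contradiction.
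\end{proof}

We next sum this estimate over all heights and locations. For $R>0$ we use the weight
\begin{equation*}
\omega(x,t)=\exp\Big(-\frac{|x|}R-\frac{|t|}{R^2}\Big).
\end{equation*}
In the rest of this section, integrals without a domain are taken over $\R^{n+1}$. If $u$ is a bounded solution, then $Hu$ is bounded by \eqref{eq:G}. So the $W^{2,1}_2$ norms of $u$ on unit cylinders are uniformly bounded, and all the weighted integrals below are finite. We set
\begin{equation*}
I=\int u^2G(u)^2\,\omega\qquad\text{and}\qquad J=\frac1{R^4}\int u^2\,\omega.
\end{equation*}

\begin{lemma}\label{lem:coercivity}
Let $f$ be as in Theorem \ref{thm:Liouville}, and let $u$ be a bounded solution in $\R^{n+1}$ without plateaus. Then, for every $R>0$,
\begin{equation*}
I\leq C\int u_t^2\,\omega+CJ.
\end{equation*}
\end{lemma}

\begin{proof}
For $i\in\mathbb Z$ we define
\begin{gather*}
s_i=2^i,\qquad\ell_i=G(s_i)^{-1/2},\qquad e_i=s_i^2\ell_i^{n-2},\\
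E_i=\{s_i\leq u<2s_i\},\qquad m_i=u_t^2\,\one_{\{s_i/A<u\leq4s_i\}}.
\end{gather*}
Note that $\sum_im_i\leq Cu_t^2$. By \eqref{eq:G}, we have $2^{-j(p-1)/2}\ell_i\leq\ell_{i+j}\leq\ell_i$ for $j\geq0$, and therefore
\begin{equation}\label{eq:subcritical}
e_{i+j}\geq2^{\delta j}e_i,\qquad\text{where }\delta=2-\tfrac12(n-2)_+(p-1)\in(0,2].
\end{equation}
The positivity of $\delta$ is the assumption $p<p_S$.

Let $z\in E_i$. We construct points $z_j\in E_{i+j}$, starting from $z_0=z$. If $u\leq4s_{i+j}$ in $Q_{A\ell_{i+j}}(z_j)$, we stop. Otherwise, by continuity, this cylinder contains a point $z_{j+1}$ with $u(z_{j+1})=s_{i+j+1}$. Since $u$ is bounded, the construction stops at some $j\geq0$. For this $j$, the cylinder $Q_{A\ell_{i+j}}(z_j)$ is contained in $z+P_{ij}$, where
\begin{equation*}
P_{ij}=\big\{(x,t):|x|<(j+1)A\ell_i,\ |t|<(j+1)A^2\ell_i^2\big\}.
\end{equation*}
Lemma \ref{lem:dissipation} at $z_j$ and \eqref{eq:subcritical} give $\int_{z+P_{ij}}m_{i+j}\geq A^{-1}2^{\delta j}e_i$. On the other hand, $u^2G(u)^2\leq4^pe_i\ell_i^{-n-2}$ on $E_i$. We conclude that
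\begin{equation}\label{eq:pointwise}
u(z)^2G(u(z))^2\leq C\sum_{j=0}^\infty2^{-\delta j}\ell_i^{-n-2}\int_{z+P_{ij}}m_{i+j}\quad\text{for all } z\in E_i.
\end{equation}

Let $\gamma=\delta(\log2)/4<1$, and consider first the indices $i$ with $A\ell_i\leq\gamma R$. For $z'\in z+P_{ij}$ we have
\begin{equation*}
\omega(z)\leq e^{(j+1)(\gamma+\gamma^2)}\omega(z')\leq2^{\delta(j+1)/2}\omega(z').
\end{equation*}
We multiply \eqref{eq:pointwise} by $\omega(z)$ and integrate over $E_i$. Using Fubini's theorem and $|P_{ij}|=C(j+1)^{n+1}\ell_i^{n+2}$, we obtain
\begin{equation*}
\int_{E_i}u^2G(u)^2\,\omega\leq C\sum_{j=0}^\infty2^{-\delta j/2}(j+1)^{n+1}\int m_{i+j}\,\omega.
\end{equation*}
The sum of the right hand side over $i$ is at most $C\int u_t^2\,\omega$. For the remaining indices, $G(u)\leq2^{p-1}\ell_i^{-2}\leq CR^{-2}$ on $E_i$, so their total contribution to $I$ is at most $CJ$.
\end{proof}

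The usual energy estimates bound the dissipation by lower order terms. Together with Lemma \ref{lem:coercivity}, they lead to the theorem.

\begin{proof}[Proof of Theorem \ref{thm:Liouville}]
Suppose that $u$ is a bounded solution without plateaus. We have $|\nabla\omega|\leq\omega/R$ and $|\omega_t|\leq\omega/R^2$. Multiplying $Hu$ by $u\omega$ and integrating by parts gives
\begin{equation*}
\int|\nabla u|^2\omega=\int u\,Hu\,\omega+\frac12\int u^2\omega_t-\int u\,\nabla u\cdot\nabla\omega.
\end{equation*}
Since $Hu\leq uG(u)$ and $R^{-2}\int u^2G(u)\,\omega\leq\sqrt{IJ}$, Young's inequality yields
\begin{equation}\label{eq:energy1}
\frac1{R^2}\int|\nabla u|^2\omega\leq2\sqrt{IJ}+2J.
\end{equation}

Let $F(s)=\int_0^sf\leq s^2G(s)/2$. The function $f$ has at most countably many discontinuities, and $u_t=0$ almost everywhere on each level set of $u$. Hence $u_t\,Hu=F(u)_t$ almost everywhere. Multiplying $Hu$ by $u_t\omega$, we find
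\begin{equation*}
\int u_t^2\,\omega=\int\Big(\frac12|\nabla u|^2-F(u)\Big)\omega_t-\int u_t\,\nabla u\cdot\nabla\omega,
\end{equation*}
where the integration by parts is justified by mollification. By Young's inequality and \eqref{eq:energy1},
\begin{equation}\label{eq:energy2}
\int u_t^2\,\omega\leq\frac2{R^2}\int\big(|\nabla u|^2+F(u)\big)\omega\leq5\sqrt{IJ}+4J.
\end{equation}
Lemma \ref{lem:coercivity} now gives $I\leq C\sqrt{IJ}+CJ$, so that $I\leq CJ$. Returning to \eqref{eq:energy1} and \eqref{eq:energy2}, we arrive at
\begin{equation}\label{eq:reverse}
I+\int u_t^2\,\omega+\frac1{R^2}\int|\nabla u|^2\omega\leq CJ.
\end{equation}

It remains to estimate $J$. Let $r=\theta R$ with $\theta\in(0,1)$. We partition $\R^{n+1}$ into boxes $P$, each the product of a cube of side $r$ and an interval of length $r^2$. Denoting by $u_P$ the average of $u$ over $P$, the Poincar\'e inequality reads
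\begin{equation*}
\int_Pu^2\leq|P|\,u_P^2+C\int_P\big(r^2|\nabla u|^2+r^4u_t^2\big).
\end{equation*}
On each box, $\omega$ varies by at most a dimensional factor. Summing over $P$ and using \eqref{eq:reverse}, we get $J\leq CR^{n-2}\sup_Pu_P^2+C\theta^2J$. We fix a universal $\theta$ so small that the last term can be absorbed. Then
\begin{equation}\label{eq:J}
I\leq CJ\leq CR^{n-2}\sup_Pu_P^2.
\end{equation}

Let $P$ have center $(x_0,t_0)$. By \eqref{eq:kernel}, there is a dimensional constant $c_0>0$ such that $u(\cdot,t_0+r^2)>c_0u_P$ on $\overline{B_r(x_0)}$. Fix $\sigma_0$ with $g(\sigma_0)>0$, and let $s=\min\{c_0u_P,\sigma_0/4\}$. Since $u$ has no plateau,
\begin{equation*}
\rho\geq r^2g(4s)\geq r^2g(\sigma_0)\Big(\frac{4s}{\sigma_0}\Big)^{p-1}.
\end{equation*}
For $R$ large this forces $s=c_0u_P$, and so $u_P\leq C_fR^{-2/(p-1)}$ with $C_f$ independent of $P$ and $R$. Therefore \eqref{eq:J} gives
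\begin{equation*}
\int u^2G(u)^2\,\omega\leq C\,C_f^2\,R^{\,n-2-\frac4{p-1}}.
\end{equation*}
The exponent is negative because $p<p_S$. As $R\to\infty$, the weight $\omega$ increases to $1$, and we obtain $uG(u)\equiv0$. This is impossible since $u>0$ and $G>0$.
\end{proof}

\section{Harnack type estimates}\label{section:Harnack}

In this section we prove Theorem \ref{thm:Harnack}. It is a consequence of the following mean value inequality, which we obtain by blow-up. The selection of the blow-up points is the usual one, compare \cite{PQS07a}.

\begin{proposition}\label{prop:mean}
There is a universal constant $C$ such that, for every $f\in\F_p$ and every solution $u$ in $Q_r(z)$,
\begin{equation*}
u(z)\leq C\fint_{Q_r(z)}u.
\end{equation*}
\end{proposition}

\begin{proof}
Suppose that the assertion is false. By \eqref{eq:rescale}, there are $f_k\in\F_p$ and solutions $u_k$ in $Q_1$ such that
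\begin{equation*}
u_k(0,0)=1\qquad\text{and}\qquad\varepsilon_k:=\int_{Q_1}u_k\to0.
\end{equation*}
Let $d(x,t)=1/2-\max\{|x|,|t|^{1/2}\}$, and let $z_k=(x_k,t_k)$ be a maximum point of $d^{n+2}u_k$ on $\overline{Q_{1/2}}$. We put $M_k=u_k(z_k)$ and $r_k=(1-2^{-1/(n+2)})\,d(z_k)$. Then
\begin{equation}\label{eq:selection}
M_k\geq1,\qquad M_kr_k^{n+2}\geq c,\qquad u_k\leq2M_k\ \text{ on }\overline{Q_{r_k}(z_k)}\subset Q_{1/2}.
\end{equation}
We define $\ell_k=\min\{r_k,\,g_k(M_k/2)^{-1/2}\}$, with the convention $0^{-1/2}=\infty$, and consider the blow-up sequence
\begin{equation*}
\bar u_k(x,t)=\frac1{M_k}\,u_k(x_k+\ell_kx,t_k+\ell_k^2t).
\end{equation*}
It consists of solutions for the nonlinearities $\bar f_k$ given by $\bar g_k(s)=\ell_k^2g_k(M_ks)$. With $R_k=r_k/\ell_k\geq1$, we have
\begin{equation*}
\bar u_k(0,0)=1,\qquad\bar u_k\leq2\ \text{ on }\overline{Q_{R_k}},\qquad\bar g_k(1/2)\leq1.
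\end{equation*}

We first show that $R_k\to\infty$. By \eqref{eq:monotone}, $H\bar u_k\leq\bar f_k(1/2)(2\bar u_k)^p\leq4^p$ on $Q_1\cap\{\bar u_k>1/2\}$. Thus Lemma \ref{lem:past} applies to $(\bar u_k-1/2)_+$ with $L=1$ and $C_0=4^p$. Setting $T_0=1/(4^{p+1}+32n)$, we obtain
\begin{equation}\label{eq:mass}
\int_{B_1}\bar u_k(y,-T)\,dy\geq\frac14(4\pi T)^{n/2}\quad\text{for } 0<T\leq T_0.
\end{equation}
Integrating in $T$, scaling back, and using \eqref{eq:selection}, we find
\begin{equation*}
\varepsilon_k\geq cM_k\ell_k^{n+2}\geq cR_k^{-n-2}.
\end{equation*}
Hence $R_k\to\infty$ and $\ell_k\to0$. In particular $\ell_k<r_k$ for $k$ large, which means that
\begin{equation}\label{eq:normalization}
\bar g_k(1/2)=1.
\end{equation}

We next control $\bar f_k$ at lower levels. Suppose that $\bar u_k$ has a plateau of height $s$, with center in $Q_{R_k}$ and radius at most $1/(8\ell_k)$. Then $u_k$ has a plateau of height $M_ks\geq s$ to which Lemma \ref{lem:spreading} applies. Therefore
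\begin{equation}\label{eq:low}
s\leq C_*\varepsilon_k.
\end{equation}
By \eqref{eq:mass} with $T=T_0$ and by \eqref{eq:kernel}, there is a universal $c_1\in(0,1)$ such that $\bar u_k(\cdot,0)>c_1$ on $\overline{B_1}$ for $k$ large. Since \eqref{eq:low} excludes plateaus of radius $1$ centered at the origin with height $s\in(C_*\varepsilon_k,c_1]$, we must have $\bar g_k(4s)\leq\rho$ for all such $s$. Together with \eqref{eq:monotone}, this gives
\begin{equation*}
\bar g_k\leq\rho\,c_1^{1-p}\quad\text{on }[5C_*\varepsilon_k,4].
\end{equation*}

We can now apply Lemma \ref{lem:compactness}. Along a subsequence, $\bar u_k$ converges to a bounded solution $\bar u$ in $\R^{n+1}$ for some $\bar f\in\F_p$, and $\bar g$ is bounded near $0$. By \eqref{eq:normalization} and \eqref{eq:semicontinuity}, $\bar f((1/2)-)\geq1/2$, so $\bar f\not\equiv0$. Theorem \ref{thm:Liouville} shows that $\bar u$ has a plateau of some height $s>0$. For $k$ large, $\bar u_k$ has the same plateau. This contradicts \eqref{eq:low} because $\varepsilon_k\to0$.
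\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Harnack}]
We may assume that $r=1$. Let $z\in B_1\times(-3,-1)$ and $z'\in B_1\times(1,3)$. The cylinder $Q_{1/2}(z)$ is contained in $B_{3/2}\times(-13/4,-3/4)$. By Proposition \ref{prop:mean} and by \eqref{eq:kernel} with $B=B_{7/4}$,
\begin{equation*}
u(z)\leq C\int_{-13/4}^{-3/4}\int_{B_{3/2}}u(y,\tau)\,dy\,d\tau\leq C\,u(z').\qedhere
\end{equation*}
\end{proof}

The same argument, with $Q_{r/2}$ in Proposition \ref{prop:mean} and $B=B_{2r}$ in \eqref{eq:kernel}, gives a universal constant $C_1\geq4$ such that every solution in $Q_{4r}$ satisfies
\begin{equation}\label{eq:Harnack_point}
u(0,0)\leq C_1\,u(x,r^2)\quad\text{for all } x\in B_r.
\end{equation}

\section{Universal estimates}\label{section:universal}

By \eqref{eq:Harnack_point}, a large value at one point makes the solution large on a whole ball at a later time. From then on it grows essentially as fast as the solution of the ordinary differential equation. Theorems \ref{thm:universal} and \ref{thm:entire} both follow from the next lemma, which expresses this fact.

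\begin{lemma}\label{lem:ODE}
Let $f\in\F_p$ be positive, let $s>0$ and $N\in\mathbb N$, and define $\tau>0$ by $\tau^2=\sum_{j=0}^{N-1}\rho/g(2^{j+2}s)$. Then
\begin{equation}\label{eq:tau}
\tau^2\leq2^p\rho\int_{4s}^{2^{N+2}s}\frac{d\sigma}{f(\sigma)}.
\end{equation}
Moreover, let $R\geq\tau$, and let $u$ be a solution in a neighborhood of $\overline{B_{2R}}\times[t_0,t_0+3\tau^2]$. If $u(\cdot,t_0)\geq s$ in $B_R$, then $u(\cdot,t_0+3\tau^2)\geq2^Ns$ in $B_R$.
\end{lemma}

\begin{proof}
By \eqref{eq:monotone}, $f\leq2^pf(a)$ on $[a,2a]$, and so $\int_a^{2a}d\sigma/f(\sigma)\geq2^{-p}/g(a)$. Summing over $a=2^{j+2}s$ gives \eqref{eq:tau}.

Let $r_j^2=\rho/g(2^{j+2}s)\leq R^2$, and suppose that $u\geq2^js$ in $B_R$ at some time $t_j$. We apply Lemma \ref{lem:growth} (i) to every ball $B_{r_j}(x_0)\subset B_R$. These balls cover $B_R$, and their doubles lie in $B_{2R}$. Hence $u\geq2^{j+1}s$ in $B_R$ at time $t_{j+1}=t_j+3r_j^2$. The lemma follows by induction.
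\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
We may assume that $\Theta(u(z))<\infty$, in which case $f$ is positive by \eqref{eq:monotone}. Let $Q_{4r}(z)\subset D$. The rescaling \eqref{eq:rescale} with $M=1$ and $\ell=r$ replaces $\Theta$ by $r^{-2}\Theta$. So it is enough to show that $\Theta(u(0,0))\geq c$ for solutions in $Q_4$.

Let $s=u(0,0)/C_1$. By \eqref{eq:Harnack_point}, $u(\cdot,1)\geq s$ in $B_1$. If $2^p\rho\,\Theta(4s)\leq1$, then Lemma \ref{lem:ODE} applies with $R=1$ for every $N$. It shows that $u$ is unbounded in $B_1\times[1,4]$, which is impossible. Thus $\Theta(4s)>2^{-p}/\rho$. Finally, \eqref{eq:monotone} gives, for $\theta\leq1$,
\begin{equation*}
\Theta(\theta a)=\theta\int_a^\infty\frac{d\sigma}{f(\theta\sigma)}\leq\theta^{1-p}\,\Theta(a).
\end{equation*}
Taking $a=u(0,0)$ and $\theta=4/C_1$ proves the first assertion.

For $D=\R^n\times(0,T)$ we have $d_D^2=\min\{t,T-t\}$. This gives the first inequality in \eqref{eq:typeI}, and it shows that $u$ is bounded on compact time intervals. Suppose that the second inequality fails at some time $t$. Then the solution of $\zeta'=f(\zeta)$ with $\zeta(t)=\|u(\cdot,t)\|_{L^\infty}$ is bounded on $[t,T]$. On $\{u>\zeta\}$ we have $H(u-\zeta)\leq f(\zeta)\big((u/\zeta)^p-1\big)$ by \eqref{eq:monotone}. On compact time intervals the right hand side is at most a constant multiple of $u-\zeta$. The maximum principle gives $u\leq\zeta$, which contradicts the unboundedness of $u$.
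\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entire}]
Let $u$ be a positive solution in $\R^n\times\R$.

To prove (i), let $s=u(0,0)/C_1$ and $N\in\mathbb N$, and let $\tau$ be as in Lemma \ref{lem:ODE}. By \eqref{eq:Harnack_point}, $u(\cdot,\tau^2)\geq s$ in $B_\tau$. Therefore $u(0,4\tau^2)\geq2^Ns$. Since $N$ is arbitrary, $u$ is unbounded.

We turn to (ii). Theorem \ref{thm:universal} with $D=\R^{n+1}$ shows that $\int_1^\infty d\sigma/f=\infty$. Suppose that $\int_0^1d\sigma/f<\infty$. Given $K>0$, let $R^2=2^p\rho\int_0^{4K}d\sigma/f$. We take $N$ so large that $s=2^{-N}K$ is less than the minimum of $u$ on $\overline{B_R}\times[-3R^2,0]$. Then $\tau\leq R$ by \eqref{eq:tau}, and Lemma \ref{lem:ODE} with $t_0=-3\tau^2$ gives $u(0,0)\geq K$. This is absurd for $K$ large.

Conversely, if both integrals diverge, then $s\mapsto\int_1^sd\sigma/f$ is a bijection from $(0,\infty)$ onto $\R$. Its inverse is a positive entire solution that does not depend on $x$.
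\end{proof}

\section{Counterexamples}\label{section:counterexample}

We show here that the hypotheses cannot be relaxed in the obvious ways. Let $n\geq3$, $q>1$, and $\beta=1/(q-1)$. As observed by Lin and Ni \cite{LN88}, the function $U(x)=(1+|x|^2)^{-\beta}$ solves
\begin{equation*}
-\Delta U=a\,U^q+b\,U^{2q-1},\qquad a=2\beta(n-2-2\beta),\quad b=4\beta(\beta+1).
\end{equation*}
It is a bounded, positive, stationary solution in the whole space, and it tends to zero at infinity. Hence it violates the conclusion of Theorem \ref{thm:Harnack} for large $r$. It also violates the conclusions of Theorems \ref{thm:universal} and \ref{thm:entire} for any positive nonlinearity with $\Theta<\infty$ for which it is a solution.

If $q=n/(n-2)$, then $a=0$ and $2q-1=p_S$. Thus the three theorems fail for $p\geq p_S$.

If $q=p$ with $n/(n-2)<p<p_S$, then $a>0$, and $U$ is a solution for
\begin{equation*}
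f(s)=s^p\big(a+b\min\{s,1\}^{p-1}\big).
\end{equation*}
This nonlinearity satisfies $as^p\leq f(s)\leq(a+b)s^p$ for all $s>0$. So the monotonicity in \eqref{a:f} cannot be replaced by monotonicity up to a constant factor, nor even by comparability with a subcritical power.

Finally, unlike in the linear theory, the cylinder in Proposition \ref{prop:mean} has to extend into the future. Indeed, $u=((p-1)(T-t))^{-1/(p-1)}$ solves $Hu=u^p$ for $t<T$, and the quotient of $u(0,0)$ by the average of $u$ over $B_1\times(-1,0)$ tends to infinity as $T\to0^+$.

\appendix

\section{Elliptic Liouville theorem}

The following theorem is essentially a special case of \cite[Theorem 1.1]{LZ03}. Since our solutions satisfy a differential inclusion, we include the proof, which follows the method of moving spheres used there.

\begin{theorem}\label{thm:elliptic}
Let $f\in\F_p$. Every bounded solution of \eqref{eq:main} in $\R^{n+1}$ that does not depend on $t$ is constant.
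\end{theorem}

\begin{proof}
The function $u=u(x)$ is positive, superharmonic, and of class $C^1$. This settles the case $n\leq2$, so we assume $n\geq3$. Let $h=-\Delta u\geq0$. For $|y|\geq\lambda>0$, set
\begin{equation*}
\theta=\frac\lambda{|y|},\qquad y^\lambda=\theta^2y,\qquad u_\lambda(y)=\theta^{n-2}u(y^\lambda),
\end{equation*}
so that $-\Delta u_\lambda(y)=\theta^{n+2}h(y^\lambda)$. In terms of $\phi(r,e)=r^{(n-2)/2}u(re)$, where $|e|=1$,
\begin{equation}\label{eq:phi}
(u-u_\lambda)(re)=r^{-(n-2)/2}\big(\phi(r,e)-\phi(\lambda^2/r,e)\big).
\end{equation}
We call $\lambda$ admissible if $u_\lambda\leq u$ outside $B_\lambda$. Our goal is to show that every $\lambda>0$ is admissible.

There is $r_0>0$ such that $\partial_r\phi>0$ for $r\leq r_0$. By the minimum principle, $u(y)\geq c|y|^{2-n}$ for $|y|\geq r_0$, with some $c>0$. Since $u_\lambda(y)\leq\lambda^{n-2}|y|^{2-n}\sup u$, all small $\lambda$ are admissible. The set of admissible radii is also closed in $(0,\infty)$. It therefore suffices to prove that, if $\lambda$ is admissible, then so is every slightly larger radius.

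Let $\lambda$ be admissible, and let $w=u-u_\lambda\geq0$. In the open set $O=\{|y|>\lambda:u(y)<u(y^\lambda)\}$, we obtain from \eqref{eq:solution} and \eqref{eq:monotone} that
\begin{equation*}
h(y)\geq\Big(\frac{u(y)}{u(y^\lambda)}\Big)^pf\big(u(y^\lambda)-\big)\geq\theta^{(n-2)p}h(y^\lambda)
\end{equation*}
almost everywhere. Since $(n-2)p<n+2$, it follows that
\begin{equation}\label{eq:w}
-\Delta w\geq\big(\theta^{(n-2)p}-\theta^{n+2}\big)h(y^\lambda)\geq0\quad\text{in } O.
\end{equation}
Let $m$ be the minimum of $u$ on $\overline{B_\lambda}$. At the points of $\{|y|>\lambda\}$ that are not in $O$, we have $w\geq m(1-\theta^{n-2})$. As $1-\theta^{n-2}$ is harmonic, the function
\begin{equation*}
\tilde w=\min\Big\{w,\ \frac m2\big(1-\theta^{n-2}\big)\Big\}
\end{equation*}
is non-negative and superharmonic in $\{|y|>\lambda\}$.

Suppose that $\tilde w\equiv0$. Then $w\equiv0$ and $O=\{|y|>\lambda\}$. By \eqref{eq:w}, $h=0$ in $B_\lambda$, and hence also outside $B_\lambda$. So $u$ is harmonic and therefore constant, which is incompatible with $u=u_\lambda$. Thus $\tilde w>0$.

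By Hopf's lemma and \eqref{eq:phi}, $\partial_r\phi(\lambda,e)>0$ for all $e$. Choose $\varepsilon\in(0,\lambda)$ such that $\partial_r\phi>0$ for $|r-\lambda|\leq\varepsilon$. By \eqref{eq:phi}, $u_\mu(y)\leq u(y)$ whenever $\lambda\leq\mu\leq|y|\leq\lambda+\varepsilon$. In the region $|y|\geq\lambda+\varepsilon$, the minimum principle for $\tilde w$ shows that $|y|^{n-2}w$ has a positive lower bound. Moreover, $|y|^{n-2}u_\mu(y)=\mu^{n-2}u(\mu^2y/|y|^2)$ converges uniformly in this region to $|y|^{n-2}u_\lambda(y)$ as $\mu\to\lambda$. Hence every $\mu>\lambda$ close to $\lambda$ is admissible.

We have shown that all radii are admissible, so $\phi$ is non-decreasing in $r$. The same holds with any center $x_0$ in place of the origin. Therefore
\begin{equation*}
(x-x_0)\cdot\nabla u(x)+\frac{n-2}2\,u(x)\geq0\quad\text{for all } x,x_0\in\R^n,
\end{equation*}
which is possible only if $\nabla u\equiv0$.
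\end{proof}

\end{document}
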